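\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\mn}{\medskip\noindent}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\osc}{osc}

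\begin{document}

\title{On the Noise Sensitivity of Events in Spin Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A theorem of Benjamini, Kalai and Schramm from 1999 says that a Boolean function of
independent bits is noise sensitive if the sum of its squared influences is small.
They asked for extensions of their theory to positively correlated measures and to the
Ising and Potts models.

We prove the theorem, with polynomial bounds, for two classes of spectrally independent
measures: for increasing functions under FKG measures of finite energy, with no locality
assumption, and for all functions under summable pair interactions. For ferromagnetic Ising
models at zero field, we show that the theorem holds if and only if the susceptibility is
bounded. On $\Z^d$ this means $\beta<\beta_c$.

Our starting point is the lemma of Kalai, Keller and Mossel that noise decreases the
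correlation of increasing functions. We combine it with an entropy inequality for the process
that reveals the spins one at a time. No Fourier expansion is needed.
\end{abstract}

\section{Introduction}

\begin{definition}
Let $Q$ be a finite set, let $\mu$ be a probability measure on $Q^n$, and let $\sigma\sim\mu$.
Let $S\subset[n]$ be independent of $\sigma$ and contain each site independently with
probability $\rho$. The \emph{noise operator} and the \emph{noise stability} of
$f:Q^n\to\R$ are
\[
T_\rho f=\E_S\,\E[f\mid\sigma_S],\qquad
\Stab_\rho(f)=\Cov(T_\rho f,f)=\E_S\Var\big(\E[f\mid\sigma_S]\big).
\]
A sequence of Boolean (that is, $\{0,1\}$-valued) functions $f_n$, each with its own measure
$\mu_n$, is \emph{noise sensitive} if $\Stab_\rho(f_n)\to0$ for every fixed $\rho<1$.
\end{definition}

Thus the noise keeps a $\rho$-fraction of the spins and resamples the others from their
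conditional law. A second natural noise is \emph{Glauber dynamics}, in which each spin is
resampled at rate $1$ given all the others. We denote its semigroup by $P_s$, and call $(f_n)$
\emph{Glauber sensitive} if $\Cov(P_sf_n,f_n)\to0$ for every fixed $s>0$. For product measures
the two notions coincide, and the main criterion for them is stated in terms of influences.

\begin{definition}
Let $\nabla_if(\sigma)=\max_{a,a'\in Q}|f(\sigma^{i\to a})-f(\sigma^{i\to a'})|$, where
$\sigma^{i\to a}$ is $\sigma$ with its $i$th spin set to $a$. The \emph{influence} of $i$ on $f$ is
$I_i(f)=\E[\nabla_if]$. We write
\[
\cH(f)=\sum_{i}I_i(f)^2,\qquad\mbox{and, if $Q=\{-1,1\}$,}\qquad
\W(f)=\sum_i\Cov(f,\sigma_i)^2 .
\]
\end{definition}

\begin{theorem}[Benjamini, Kalai and Schramm \cite{BKS}]\label{Thm:BKS}
Under the uniform measure on $\{-1,1\}^n$, Boolean functions with $\cH(f_n)\to0$ are noise
sensitive. For increasing functions the converse holds too.
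\end{theorem}

Keller and Kindler \cite{KK} proved the quantitative form
$\Stab_{1-\eps}(f)\le C\cH(f)^{c\eps}$, also for biased product measures. Other proofs and
variants appear in \cite{AHT,Bouyrie,EG}.

Among the problems raised in \cite{BKS} is to extend the theory to the Ising and Potts models,
and more generally to measures under which increasing functions are positively correlated. For
lower bounds on influences this has largely been done. Graham and Grimmett \cite{GG} proved a
KKL theorem for FKG measures, with conditional influences (normalized covariances) in place of
$I_i$. Koehler, Lifshitz, Minzer and Mossel \cite{KLMM} proved the KKL theorem and Talagrand's
variance bound for bounded-degree Markov random fields with a log-Sobolev inequality.

Less is known about noise. Tassion and Vanneuville \cite{TV} proved Glauber sensitivity of
crossing events for the Ising model on the triangular lattice at $\beta<\beta_c$, by
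percolation arguments. Chandrasekaran, Gaitonde, Moitra and Vasilyan \cite{CGMV} showed that
certain classes of noise \emph{stable} functions remain stable under Ising measures. We know of
no earlier version of Theorem~\ref{Thm:BKS} for the Ising model, even at very high temperature.
The known proofs use the commutation of discrete derivatives with the noise operator, which
fails for dependent spins.

\bigskip

Positive correlation alone does not suffice (Example~5.1), so some mixing has to be assumed.
We assume only a bound on covariance matrices.

\begin{definition}\label{Def:Tame}
The measure $\mu$ is \emph{$(b,\chi)$-tame} if

\mn{\rm(a)} $\mu(\sigma_i=a\mid\sigma_{[n]\setminus\{i\}})\ge b>0$ for all $i$ and $a$, and

\mn{\rm(b)} conditionally on any values of any set of spins, the covariance matrix of the
indicators $\1\{\sigma_i=a\}$, $(i,a)\in[n]\times Q$, has operator norm at most $\chi$.
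\end{definition}

Condition (a) is finite energy. Given (a), condition (b) is equivalent to the \emph{spectral
independence} of Anari, Liu and Oveis Gharan \cite{ALO}. It is known for many models, for
example for the Potts model under Dobrushin's condition (see \cite{BCC,CLV}).

A measure on $\{-1,1\}^n$ is \emph{FKG} if $\mu(x\vee y)\mu(x\wedge y)\ge\mu(x)\mu(y)$ for all
$x,y$. Our first theorem characterizes the noise sensitive increasing events for all tame FKG
measures. The interactions may have any range and involve any number of spins.

\begin{theorem}\label{Thm:FKG}
Let $\mu$ be a $(b,\chi)$-tame FKG measure, let $f:\{-1,1\}^n\to\R$ be increasing, and let
$0<\rho<1$. Then
\begin{equation}\label{Eq:FKG}
c\,\W(f)\le\Stab_\rho(f)\le C\,\W(f)^{\theta}\Var(f)^{1-\theta},
\end{equation}
where $c,C>0$ and $\theta\in(0,1)$ depend only on $b,\chi,\rho$. In particular, for fixed $b$ and
$\chi$, increasing Boolean functions are noise sensitive if and only if $\W(f_n)\to0$.
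\end{theorem}

The proof builds on an idea of Kalai, Keller and Mossel \cite{KKM}. They showed that for the
uniform measure and increasing $f,g$, the correlation $\Cov(T_\rho f,g)$ is monotone in $\rho$.
This let them estimate the correlation at a convenient noise level and then carry the estimate
to another level at no cost. Their lemma remains true for FKG measures, one site at a time.

\begin{lemma}\label{Lemma:Main}
Let $\mu$ be an FKG measure of full support and let $f,g$ be increasing. Then
$S\mapsto\Cov(\E[f\mid\sigma_S],g)$ is non-decreasing under inclusion. Hence
$\rho\mapsto\Cov(T_\rho f,g)$ is non-decreasing.
\end{lemma}

We apply the lemma with $g=\sigma_i$. It then controls the correlations of $f$ with single
spins after any set of spins has been revealed, and this replaces the missing commutation.

\medskip

For pair interactions we can drop monotonicity of both the measure and the function, and
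obtain Theorem~\ref{Thm:BKS} with its original hypothesis.

\begin{definition}
The measure $\mu$ is an \emph{$L$-bounded pair model} if
\[
\mu(\sigma)\propto\exp\Big(\sum_ih_i(\sigma_i)+\sum_{\{i,j\}}\Phi_{ij}(\sigma_i,\sigma_j)\Big),
\qquad \|h_i\|_\infty+\sum_{j\ne i}\|\Phi_{ij}\|_\infty\le L\quad\mbox{for all }i .
\]
Such a measure satisfies Definition~\ref{Def:Tame}(a) with $b=e^{-2L}/|Q|$.
\end{definition}

\begin{theorem}\label{Thm:Pair}
Let $\mu$ be an $L$-bounded pair model satisfying Definition~\ref{Def:Tame}(b), let
$f:Q^n\to\R$, and let $0<\rho<1$. Then
\begin{equation}\label{Eq:Pair}
\Stab_\rho(f)\le C\,\cH(f)^\theta\Var(f)^{1-\theta},
\end{equation}
where $C$ and $\theta\in(0,1)$ depend only on $|Q|,L,\chi,\rho$. For fixed $|Q|,L,\chi$, Boolean
functions with $\cH(f_n)\to0$ are both noise sensitive and Glauber sensitive.
\end{theorem}

A \emph{ferromagnetic Ising model} is a pair model with $Q=\{-1,1\}$ and
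$\Phi_{ij}=J_{ij}\sigma_i\sigma_j$, where $J_{ij}\ge0$. Let $G$ be the matrix of correlations
$\E[\sigma_i\sigma_j]$ in the model with the same couplings and zero field ($h\equiv0$). We call
its operator norm $\|G\|$ the \emph{susceptibility}. For these models we determine exactly when
Theorem~\ref{Thm:BKS} holds.

\begin{theorem}\label{Thm:Ising}
Let $(\mu_n)$ be a sequence of $L$-bounded ferromagnetic Ising models at zero field. The following
are equivalent.

\mn{\rm(a)} The susceptibilities $\|G_n\|$ are bounded.

\mn{\rm(b)} Every sequence of Boolean functions with $\cH(f_n)\to0$ is noise sensitive.

\mn{\rm(c)} Every sequence of Boolean functions with $\cH(f_n)\to0$ is Glauber sensitive.

\mn For the nearest-neighbour model on growing boxes in $\Z^d$, $d\ge2$, with free boundary
conditions, these statements hold if and only if $\beta<\beta_c(d)$.
\end{theorem}

Our last theorem gives the dependence on the amount of noise, under the log-Sobolev inequality
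\begin{equation}\label{Eq:LSI}
\Ent(g^2)\le C_0\sum_j\E[(\nabla_jg)^2]\qquad\mbox{for all }g:Q^n\to\R,
\end{equation}
where $\Ent(w)=\E[w\log w]-\E[w]\log\E[w]$. This inequality holds, uniformly in the volume, for
the Ising model on $\Z^d$ at every $\beta<\beta_c$ \cite{BD}.

\begin{theorem}\label{Thm:Rate}
Suppose that $\mu$ satisfies \eqref{Eq:LSI}. Put $H=\W(f)$ in the setting of
Theorem~\ref{Thm:FKG}, and $H=\cH(f)$ in the setting of Theorem~\ref{Thm:Pair}. Then for all
$0<\eps<1$,
\[
\Stab_{1-\eps}(f)\le C\,H^{c\eps}\Var(f)^{1-c\eps},
\]
where $C$ and $c\in(0,1)$ depend only on $C_0,b,\chi$, respectively on $C_0,|Q|,L,\chi$. In the
second setting, Boolean functions with $\cH(f_n)\to0$ satisfy $\Cov(P_{s_n}f_n,f_n)\to0$
whenever $s_n\log(1/\cH(f_n))\to\infty$.
\end{theorem}

This matches the Keller--Kindler bound. The tribes function shows that the noise level
$1/\log(1/H)$ cannot be lowered, even for the uniform measure.

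\medskip

Section~\ref{sec:noise} introduces the revealing process and proves Lemma~\ref{Lemma:Main}.
Section~\ref{sec:general} contains a stability bound for all tame measures, from which
Theorem~\ref{Thm:FKG} follows. Theorems~\ref{Thm:Pair} and~\ref{Thm:Rate} are proved in
Section~\ref{sec:pair}. Section~\ref{sec:tight} contains the proof of Theorem~\ref{Thm:Ising},
an application, and two counterexamples. Section~\ref{sec:open} lists some remaining questions.

\section{Noise and Conditional Correlation}\label{sec:noise}

\subsection{Preliminaries}

Throughout, $\mu$ is $(b,\chi)$-tame unless stated otherwise, and $\kappa=\max(1,\chi/b)$. The
Euclidean norm is denoted by $|\cdot|$.

\begin{notation}
A \emph{pinning} $\tau$ assigns spins to some of the sites. The other sites are \emph{free}. We
regard $\sigma_S$ as a pinning, and write $\mu^\tau,\E^\tau,\Cov^\tau,\Ent^\tau$ for the
conditioned objects. For $\alpha=(j,a)\in[n]\times Q$, put $\xi_\alpha=\1\{\sigma_j=a\}$ and
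\[
p_\alpha(\tau)=\E^\tau[\xi_\alpha],\qquad c^f_\alpha(\tau)=\Cov^\tau(f,\xi_\alpha),\qquad
\Sigma_{\alpha\gamma}(\tau)=\Cov^\tau(\xi_\alpha,\xi_\gamma).
\]
We call $\alpha$ free if $j$ is free, and then $\tau^\alpha$ is $\tau$ extended by $\sigma_j=a$.
\end{notation}

If $\alpha$ is not free then $c^f_\alpha=0$. If it is free, then $p_\alpha\ge b$ and
\begin{equation}\label{Eq:Increment}
\E^{\tau^\alpha}[f]-\E^\tau[f]=c^f_\alpha(\tau)/p_\alpha(\tau).
\end{equation}
So for a free site $j$, the law of total covariance reads
\begin{equation}\label{Eq:Total}
\sum_{\alpha\in\{j\}\times Q}p_\alpha\big(\Cov^{\tau^\alpha}(f,g)-\Cov^\tau(f,g)\big)
=-\sum_{\alpha\in\{j\}\times Q}\frac{c_\alpha^fc_\alpha^g}{p_\alpha}.
\end{equation}

Now reveal each spin of $\sigma\sim\mu$ at an independent exponential time of mean $1$. Let
$S_t$ be the set of sites revealed by time $t$, which has density $\rho=1-e^{-t}$, and let
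$X_t=\sigma_{S_t}$. (This is coordinate-by-coordinate localization, see \cite{CE}.) The process
$X_t$ is a finite Markov chain on pinnings. Its generator and carr\'e du champ are
\[
\cL u(\tau)=\sum_{\alpha\text{ free}}p_\alpha(\tau)\big(u(\tau^\alpha)-u(\tau)\big),\qquad
\Gamma(u)(\tau)=\sum_{\alpha\text{ free}}p_\alpha(\tau)\big(u(\tau^\alpha)-u(\tau)\big)^2,
\]
so that $\cL(u^2)=2u\cL u+\Gamma(u)$. For a fixed $f$ we write $c=(c^f_\alpha)_\alpha$ and
\[
A(t)=\E|c(X_t)|^2,\qquad B(t)=\sum_\alpha\E_{S_t}\big(\E_\sigma|c_\alpha(\sigma_{S_t})|\big)^2 .
\]
Note that $B\le A$.

\begin{claim}\label{Claim:Basic}
For all $f:Q^n\to\R$ and $t\ge0$:

\mn{\rm(a)} $\int_0^tA\le\Stab_{1-e^{-t}}(f)\le b^{-1}\int_0^tA$, and
$\E\Var(f\mid X_t)\le b^{-1}\int_t^\infty A$.

\mn{\rm(b)} $A(t)\le\kappa\Var(f)$.

\mn{\rm(c)} $A'(t)\ge-2\kappa A(t)+\sum_\alpha\E\,\Gamma(c_\alpha)(X_t)$. In particular,
$e^{2\kappa t}A(t)$ is non-decreasing.
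\end{claim}

\begin{proof}
By \eqref{Eq:Total}, $\frac{d}{dt}\E\Var(f\mid X_t)=-\E\sum_{\alpha\text{ free}}
c_\alpha^2/p_\alpha$. Since $b\le p_\alpha\le1$, this gives (a). For (b), note that
$|c|^2=\Cov^\tau(f,\sum_\alpha c_\alpha\xi_\alpha)\le\sqrt{\chi\Var^\tau(f)}\,|c|$, and average
over $\tau$. For (c), apply \eqref{Eq:Total} with $g=\xi_\gamma$ to get
$\cL c_\gamma=-\sum_{\alpha\text{ free}}\Sigma_{\gamma\alpha}c_\alpha/p_\alpha$. Hence
$|\cL c|\le\kappa|c|$, and (c) follows from the formula for $\cL(c_\alpha^2)$.
\end{proof}

\subsection{Proof of Lemma~\ref{Lemma:Main}}

The FKG condition is preserved by pinning. So by the FKG inequality \cite{FKG}, both
$\Cov^\tau(f,\sigma_j)$ and $\Cov^\tau(g,\sigma_j)$ are nonnegative. As
$c^f_{(j,\pm1)}=\pm\frac12\Cov^\tau(f,\sigma_j)$, each product $c_\alpha^fc_\alpha^g$ in
\eqref{Eq:Total} is nonnegative. Thus $\E\Cov(f,g\mid\sigma_S)$ does not increase when a site is
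added to $S$. The lemma follows, since
\[
\Cov(\E[f\mid\sigma_S],g)=\Cov(f,g)-\E\Cov(f,g\mid\sigma_S).\eqno\qed
\]

\begin{corollary}\label{Cor:B}
If $\mu$ is FKG and $f$ is increasing, then $B(t)\le\W(f)/2$ for all $t\ge0$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{Lemma:Main} with $g=\sigma_i$, comparing $S$ with $\emptyset$. We get
\[
\E|\Cov(f,\sigma_i\mid\sigma_S)|=\E\Cov(f,\sigma_i\mid\sigma_S)\le\Cov(f,\sigma_i).\qedhere
\]
\end{proof}

\section{A Stability Bound for Tame Measures}\label{sec:general}

All our upper bounds come from the following statement, which needs no monotonicity.

\begin{proposition}\label{Prop:Main}
Let $f:Q^n\to\R$, and suppose that $B(t)\le H$ for all $t\ge t_0$.

\mn{\rm(a)} For $0<\rho<1$ we have $\Stab_\rho(f)\le CH^\theta\Var(f)^{1-\theta}$, where $C$ and
$\theta\in(0,1)$ depend only on $b,\chi,t_0,\rho$.

\mn{\rm(b)} If \eqref{Eq:LSI} holds, then $\Stab_{1-\eps}(f)\le CH^{c_1\eps}\Var(f)^{1-c_1\eps}$
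for all $0<\eps<1$, where $C$ and $c_1\in(0,1)$ depend only on $b,\chi,t_0,C_0$.
\end{proposition}

The idea is as follows. If $A(t)$ is much larger than $B(t)$, then the functions $c_\alpha$ are
concentrated on rare pinnings, and so have large entropy. An entropy inequality for $X_t$ then
makes the term $\sum\E\Gamma(c_\alpha)$ in Claim~\ref{Claim:Basic}(c) outweigh the term
$2\kappa A$ that accounts for the dependence between spins. Hence $A$ grows fast. Since $A$ is
bounded at time $t+1$, it must have been small at time $t$.

Comparing $L^1$ and $L^2$ norms through entropy is a device of Falik and Samorodnitsky
\cite{FS}. For product measures, Eldan and Gross \cite{EG} studied noise sensitivity by following
the gradient of $f$ along a stochastic process.

\subsection{Two entropy lemmas}

The first lemma is essentially due to Chen, Liu and Vigoda \cite{CLV} (see also \cite{CE}). We
include a short proof.

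\begin{lemma}\label{Lemma:Level1}
For every pinning $\tau$ and every $w:Q^n\to(0,\infty)$,
\[
\sum_\alpha\Cov^\tau(w,\xi_\alpha)^2\le4\kappa\,\E^\tau[w]\,\Ent^\tau(w).
\]
\end{lemma}

\begin{proof}
Let $\nu$ be the probability measure proportional to $w\mu$, and let $p^\nu_\alpha$ and $\cL^\nu$
be its marginals and generator. Put
\[
\delta_\alpha=p^\nu_\alpha-p_\alpha=\frac{\Cov^\tau(w,\xi_\alpha)}{\E^\tau[w]},\qquad
D=\frac{\Ent^\tau(w)}{\E^\tau[w]},
\]
so that $D(\tau)$ is the relative entropy of $\nu^\tau$ with respect to $\mu^\tau$. We have
$\cL^\nu p^\nu=0$ and $\cL p=0$. So by \eqref{Eq:Increment},
\[
\cL^\nu\delta_\gamma=-(\cL^\nu-\cL)p_\gamma
=-\sum_{\alpha\text{ free}}\Sigma_{\gamma\alpha}\delta_\alpha/p_\alpha ,
\]
and therefore $\cL^\nu|\delta|^2\ge-2\kappa|\delta|^2$. By the chain rule, $-\cL^\nu D$ is the sum
over free sites of the relative entropies of the one-site marginals. By Pinsker's inequality this
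sum is at least $|\delta|^2/2$. Run the revealing process $X^\nu_t$ of $\nu$ from $\tau$. Then
\[
D(\tau)\ge\frac12\int_0^\infty\E|\delta(X^\nu_t)|^2\,dt
\ge\frac12\int_0^\infty e^{-2\kappa t}|\delta(\tau)|^2\,dt=\frac{|\delta(\tau)|^2}{4\kappa}.
\qedhere
\]
\end{proof}

The second lemma bounds the entropy of a function of $X_t$ by its response to revealing one more
spin.

\begin{lemma}\label{Lemma:Entropy}
For every real function $u$ on pinnings and every $t\ge0$,
\begin{equation}\label{Eq:Entropy}
\E_{S_t}\Ent_\sigma\big(u(\sigma_{S_t})^2\big)\le\Lambda(t)\,\E\,\Gamma(u)(X_t),
\end{equation}
where $\Lambda(t)=e^{C(t+1)}$ and $C=C(b,\chi)$. If \eqref{Eq:LSI} holds, one may instead take
$\Lambda(t)=(1+4C_0/b)e^t$.
\end{lemma}

\begin{proof}
Replacing $u$ by $|u|$ plus a small constant, we may assume $u>0$. Put $M=\E\Gamma(u)(X_t)$, and
for $0\le s\le t$ put
\[
w_s=e^{(t-s)\cL}(u^2),\qquad \eta(s)=\E\Ent\big(u(X_t)^2\mid X_s\big).
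\]
Then $w_s(X_s)=\E[u(X_t)^2\mid X_s]$ and $\eta(t)=0$. By Jensen's inequality, the left hand side
of \eqref{Eq:Entropy} is at most $\eta(0)$. Differentiating $\E[(w_s\log w_s)(X_s)]$ gives
\[
-\eta'(s)=\E\sum_{\alpha\text{ free}}p_\alpha(X_s)\,w_s(X_s)\,
\psi\Big(\frac{w_s(X_s^\alpha)}{w_s(X_s)}\Big),\qquad\psi(z)=z\log z-z+1 .
\]
Let $s<t$ and $r=1-e^{-(t-s)}$. Starting from $\tau$ at time $s$, a free site $j$ is revealed by
time $t$ with value $a$ with probability at least $rb$. Given this, the mean of $u(X_t)^2$ is
$w_s(\tau^{(j,a)})$. Hence $w_s(\tau^\alpha)/w_s(\tau)\le1/(rb)$. Also,
$\psi(z)\le C_1(1+\log^+z)(\sqrt z-1)^2$ for an absolute constant $C_1$, as one sees by comparing
the two sides at $0$, $1$ and $\infty$. Therefore
\begin{equation}\label{Eq:Eta}
-\eta'(s)\le m(s)\,\E\,\Gamma(\sqrt{w_s})(X_s),\qquad m(s)=C_1\log\frac{e}{rb}.
\end{equation}

To bound $\Gamma(\sqrt{w_s})(\tau)$, let $\sigma\sim\mu^\tau$, and let $R$ be an independent random
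set containing each free site with probability $r$. Let $U(R)$ be the value of $u$ at $\tau$
extended by $\sigma_R$, and let $\bar w(\sigma)=\E_R[U(R)^2]$. For a free $\alpha=(j,a)$ we have
\[
w_s(\tau)=\E[U(R)^2],\qquad w_s(\tau^\alpha)=\E[U(R\cup\{j\})^2\mid\sigma_j=a].
\]
We compare both with $v_\alpha=\E[U(R)^2\mid\sigma_j=a]$. By the triangle inequality in $L^2$,
\[
\sum_{\alpha\text{ free}} p_\alpha\big(\sqrt{w_s(\tau^\alpha)}-\sqrt{v_\alpha}\big)^2
\le\sum_{j\text{ free}}\E\big(U(R\cup\{j\})-U(R)\big)^2=\E[\Gamma(u)(X_t)\mid X_s=\tau].
\]
Next, $v_\alpha-w_s(\tau)=\Cov^\tau(\bar w,\xi_\alpha)/p_\alpha$ by \eqref{Eq:Increment}. Using
$(\sqrt x-\sqrt y)^2\le(x-y)^2/y$, Lemma~\ref{Lemma:Level1} and Jensen's inequality, we get
\[
\sum_{\alpha\text{ free}} p_\alpha\big(\sqrt{v_\alpha}-\sqrt{w_s(\tau)}\big)^2
\le k\Ent^\tau(\bar w)\le k\Ent\big(u(X_t)^2\mid X_s=\tau\big),\qquad k=\frac{4\kappa}b .
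\]
So \eqref{Eq:Eta} yields $-\eta'(s)\le2m(s)(M+k\eta(s))$. Since
$\int_0^tm\le C_1(t\log(e/b)+\pi^2/6)$, Gr\"onwall's inequality gives
$M+k\eta(0)\le Me^{C(t+1)}$. As $k\ge1$, this proves the first assertion.

Now assume \eqref{Eq:LSI}, and apply it to $g(\sigma)=u(\sigma_S)$ for each fixed $S$. Let
$\Gamma_j$ be the part of $\Gamma$ coming from site $j$. If $j\notin S$ then $\nabla_jg=0$. If
$j\in S$ then $(\nabla_jg)^2\le(4/b)\Gamma_j(u)(\sigma_{S\setminus\{j\}})$. Finally,
\[
\E\big[\1\{j\in S_t\}\,\Gamma_j(u)(\sigma_{S_t\setminus\{j\}})\big]=(e^t-1)\,\E\,\Gamma_j(u)(X_t).
\]
Summing over $j$ proves the second assertion.
\end{proof}

\subsection{Proof of Proposition~\ref{Prop:Main}}

By homogeneity we may assume $\Var(f)=1$. For any random variable $Z$, Jensen's inequality gives
$\Ent(Z^2)\ge\E[Z^2]\log(\E[Z^2]/(\E|Z|)^2)$. Apply this to $Z=c_\alpha(\sigma_S)$ for each $\alpha$
and $S$. By Lemma~\ref{Lemma:Entropy} and the log-sum inequality,
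\begin{equation}\label{Eq:FS}
\Lambda(s)\sum_\alpha\E\,\Gamma(c_\alpha)(X_s)\ge A(s)\log\frac{A(s)}{B(s)}
\qquad\mbox{whenever }A(s)>0 .
\end{equation}

Fix $t\ge t_0$, and put $\Lambda=\Lambda(t+1)$ and $\theta_t=1-e^{-1/\Lambda}$. We claim that
\begin{equation}\label{Eq:A}
A(t)\le\kappa e^{2\kappa}H^{\theta_t}.
\end{equation}
We may assume $A(t)>0$. Then $A$ and $B$ are positive on $[t,t+1]$, and $H>0$. Let
$y=\log(A/H)$. By Claim~\ref{Claim:Basic}(c) and \eqref{Eq:FS}, we have $y'\ge-2\kappa+y/\Lambda$ on
this interval. So $e^{-s/\Lambda}(y(s)-2\kappa\Lambda)$ is non-decreasing there, and
\[
y(t)\le2\kappa\Lambda\theta_t+(1-\theta_t)\,y(t+1)\le2\kappa+(1-\theta_t)\log(\kappa/H),
\]
where we used Claim~\ref{Claim:Basic}(b). This proves \eqref{Eq:A}.

For (a), take $t=\max(t_0,\log\frac1{1-\rho})$. By Claim~\ref{Claim:Basic}(a),(c), we have
$\Stab_\rho(f)\le b^{-1}te^{2\kappa t}A(t)$, and \eqref{Eq:A} completes the proof.

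For (b), we may assume $H<1$, because $\Stab_{1-\eps}(f)\le1$. With the second choice of $\Lambda$
in Lemma~\ref{Lemma:Entropy}, $\theta_t$ is at least a constant times $e^{-t}$. Also
$A(s)\le e^{2\kappa t_0}A(t_0)$ for $s\le t_0$. So \eqref{Eq:A} gives $A(s)\le C_2H^{c_1e^{-s}}$ for all
$s\ge0$, with suitable $C_2$ and $c_1\in(0,1)$. Substituting $x=e^{-s}$,
\[
\Stab_{1-\eps}(f)\le\frac{C_2}b\int_\eps^1H^{c_1x}\,\frac{dx}x
\le\frac{C_2}b\cdot\frac{H^{c_1\eps}}{c_1\eps\log(1/H)} .
\]
This suffices if $c_1\eps\log(1/H)\ge1$. Otherwise $\Stab_{1-\eps}(f)\le1\le eH^{c_1\eps}$. \qed

\subsection{Proof of Theorem~\ref{Thm:FKG}}

The upper bound follows from Corollary~\ref{Cor:B} and Proposition~\ref{Prop:Main}(a), with
$t_0=0$. For the lower bound, let $\rho=1-e^{-t}$ and note that $A(0)=\W(f)/2$. By
Claim~\ref{Claim:Basic}(a),(c),
\begin{equation}\label{Eq:Lower}
\Stab_\rho(f)\ge A(0)\,\frac{1-e^{-2\kappa t}}{2\kappa}\ge\frac{\rho}{4\kappa}\W(f).
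\end{equation}
This last bound holds for every $f$ and every tame measure on $\{-1,1\}^n$. \qed

\section{Pair Interactions}\label{sec:pair}

In this section $\mu$ is an $L$-bounded pair model and $b=e^{-2L}/|Q|$. Corollary~\ref{Cor:B} is
no longer available. However, Proposition~\ref{Prop:Main} needs a bound on $B(t)$ only for large
$t$. At such times the free sites are sparse and interact only in small clusters, whatever the
temperature.

\subsection{A cluster estimate}

The Dirichlet form of Glauber dynamics is
$\cE(f)=\sum_j\E\Var(f\mid\sigma_{[n]\setminus\{j\}})$. By finite energy,
$\cE(f)\ge b^2\sum_j\E[(\nabla_jf)^2]$.

\begin{lemma}\label{Lemma:Cluster}
There are $t_0$ and $C$, depending only on $|Q|$ and $L$, such that for all $f$ and all $t\ge t_0$,
\[
B(t)\le|Q|\,\cH(f)\qquad\mbox{and}\qquad A(t)\le Ce^{-t}\cE(f).
\]
\end{lemma}

\begin{proof}
We use an exchange argument in the spirit of disagreement percolation \cite{vdB}. Write
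$K_e=\|\Phi_e\|_\infty$ for each pair $e$. For nonempty $Y\subset[n]$ put
\[
z(Y)=\sum_{T}\prod_{e\in T}4K_e ,
\]
where $T$ ranges over the trees with vertex set $Y$. Let $\lambda_0=1/(e(4L+1))$. Then
\begin{equation}\label{Eq:Trees}
\sum_{Y\ni i}\lambda^{|Y|}z(Y)\le e\lambda\le1\qquad\mbox{for all $i$ and all $\lambda\le\lambda_0$}.
\end{equation}
Indeed, let $Z_d(i)$ be the contribution of the trees of depth at most $d$ when rooted at $i$. Then
$Z_0(i)=\lambda$, and by induction
$Z_{d+1}(i)\le\lambda\prod_{j\ne i}(1+4K_{ij}Z_d(j))\le\lambda e^{4Le\lambda}\le e\lambda$.

Let $\osc_Yf(\sigma)$ be the largest change in $f(\sigma)$ that can be made by altering spins in
$Y$. Alter them one at a time, and note that given the spins outside $Y$, each configuration on
$Y$ has probability at least $b^{|Y|}$. This shows that for $q\in\{1,2\}$,
\begin{equation}\label{Eq:Osc}
\E[(\osc_Yf)^q]\le|Y|^{q-1}b^{-|Y|}\sum_{j\in Y}\E[(\nabla_jf)^q]
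\le(2/b)^{|Y|}\sum_{j\in Y}\E[(\nabla_jf)^q].
\end{equation}

Fix $S$, let $F=[n]\setminus S$, and fix $\alpha=(i,a)$ with $i\in F$. Write
$\exp(\Phi_e+K_e)=1+\phi_e$, so that $\phi_e\ge0$. Given $\sigma$, form a graph $\omega$ on $F$ by
including each pair $e$ independently with probability $\phi_e/(1+\phi_e)\le2K_e$. Given
$\sigma_S$, the probability of $(\sigma_F,\omega)$ is a product of one-site factors times
$\prod_{e\in\omega}\phi_e(\sigma)$.

Let $(\sigma',\omega')$ be a conditionally independent copy given $\sigma_S$, and let $\cC$ be the
component of $i$ in $\omega\cup\omega'$. Exchange the spins and the edges inside $\cC$ between the
two copies. This is an involution that preserves $\cC$. It also preserves the joint law, as no
edge of $\omega\cup\omega'$ leaves $\cC$. It reverses the sign of
$\Delta=\xi_\alpha(\sigma)-\xi_\alpha(\sigma')$, and turns $\sigma$ into a configuration
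$\tilde\sigma$ that agrees with $\sigma$ outside $\cC$. Hence
\[
c_\alpha(\sigma_S)=\E[f(\sigma)\Delta\mid\sigma_S]
=\tfrac12\E[(f(\sigma)-f(\tilde\sigma))\Delta\mid\sigma_S],
\]
and so $|c_\alpha(\sigma_S)|\le\E[\osc_{\cC}f(\sigma)\mid\sigma_S]$. A union bound over spanning
trees gives $\Pr[\cC=Y\mid\sigma,\sigma']\le z(Y)$. By Jensen's inequality and \eqref{Eq:Osc},
\begin{equation}\label{Eq:Cluster}
\E_\sigma|c_\alpha(\sigma_S)|^q\le\sum_{Y:\,i\in Y\subset F}z(Y)(2/b)^{|Y|}
\sum_{j\in Y}\E[(\nabla_jf)^q],\qquad q=1,2 .
\end{equation}

Define $t_0$ by $e^{-t_0}=b^2\lambda_0^2/16$. Let $t\ge t_0$, $\eps=e^{-t}$ and $S=S_t$, so that
$\Pr[Y\subset F]=\eps^{|Y|}$. Take $q=2$ in \eqref{Eq:Cluster}, average over $S$ and sum over
$\alpha$. Each $Y$ is counted $|Q||Y|\le|Q|2^{|Y|}$ times, so \eqref{Eq:Trees} gives
\[
A(t)\le|Q|\sum_j\E[(\nabla_jf)^2]\sum_{Y\ni j}z(Y)(4\eps/b)^{|Y|}
\le\frac{4e|Q|}{b^3}\,\eps\,\cE(f).
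\]
For $q=1$, apply Cauchy--Schwarz with the weights $\lambda_0^{|Y|}z(Y)$, whose sum is at most $1$:
\[
\big(\E_\sigma|c_\alpha(\sigma_S)|\big)^2\le\sum_{Y:\,i\in Y\subset F}z(Y)
\Big(\frac4{b^2\lambda_0}\Big)^{|Y|}|Y|\sum_{j\in Y}I_j(f)^2 .
\]
Averaging and summing as before,
\[
B(t)\le|Q|\sum_jI_j(f)^2\sum_{Y\ni j}z(Y)\Big(\frac{16\eps}{b^2\lambda_0}\Big)^{|Y|}
\le|Q|\,\cH(f).\qedhere
\]
\end{proof}

The second estimate of the lemma lets us compare the two kinds of noise.

\begin{corollary}\label{Cor:Glauber}
For every $L$-bounded pair model, every Boolean $f$, and all $s>0$ and $0<\eps\le e^{-t_0}$,
\[
0\le\Cov(P_sf,f)\le\sqrt{\Stab_{1-\eps}(f)}+C\sqrt{\eps/s},
\]
where $C=C(|Q|,L)$. In particular, noise sensitivity implies Glauber sensitivity.
\end{corollary}

\begin{proof}
Let $\bar f=f-\E f$, $g=P_s\bar f$ and $e^{-t}=\eps$. By the spectral theorem, $\E[\bar fg]\ge0$,
$\|g\|_2\le1$ and $\cE(g)\le1/s$. Claim~\ref{Claim:Basic}(a) uses only finite energy. Together
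with Lemma~\ref{Lemma:Cluster}, applied to $g$, it gives $\E\Var(g\mid X_t)\le C^2\eps/s$. Now
apply Cauchy--Schwarz to both terms in
\[
\E[\bar fg]=\E\big[\E[\bar f\mid X_t]\,g\big]+\E\big[\bar f\,(g-\E[g\mid X_t])\big].\qedhere
\]
\end{proof}

\subsection{Proof of Theorems~\ref{Thm:Pair} and~\ref{Thm:Rate}}

Inequality \eqref{Eq:Pair} follows from Lemma~\ref{Lemma:Cluster} and
Proposition~\ref{Prop:Main}(a). Glauber sensitivity then follows from
Corollary~\ref{Cor:Glauber}.

The bound of Theorem~\ref{Thm:Rate} is Proposition~\ref{Prop:Main}(b), combined with
Corollary~\ref{Cor:B} in the first setting and with Lemma~\ref{Lemma:Cluster} in the second. For
the last assertion, let $l_n=\log(1/\cH(f_n))$ and $\eps_n=\min(e^{-t_0},\sqrt{s_n/l_n})$. Then
$\eps_nl_n\to\infty$ and $\eps_n/s_n\to0$, so both terms in Corollary~\ref{Cor:Glauber} tend to
zero. \qed

\section{Tightness and the Ising Model}\label{sec:tight}

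\subsection{Proof of Theorem~\ref{Thm:Ising}}

We use two known inequalities for ferromagnetic Ising models on finite graphs.

\begin{theorem}[Ding, Song and Sun \cite{DSS}]\label{Thm:DSS}
For any external field, with values in $[-\infty,\infty]$, and all $i,j$, we have
$\Cov(\sigma_i,\sigma_j)\le G_{ij}$.
\end{theorem}

\begin{theorem}[Lebowitz \cite{Lebowitz}]\label{Thm:Lebowitz}
At zero field, $\E[\sigma_i\sigma_j\sigma_k\sigma_l]\le G_{ij}G_{kl}+G_{ik}G_{jl}+G_{il}G_{jk}$
for all $i,j,k,l$.
\end{theorem}

A pinning is an infinite field. So by Theorem~\ref{Thm:DSS} and the FKG inequality,
\begin{equation}\label{Eq:DSS}
0\le\Cov^\tau(\sigma_i,\sigma_j)\le G_{ij}\qquad\mbox{for every field and every pinning $\tau$}.
\end{equation}
Thus Definition~\ref{Def:Tame}(b) holds with $\chi=\|G\|$. Hence (a) implies (b) by
Theorem~\ref{Thm:Pair}, and (b) implies (c) by Corollary~\ref{Cor:Glauber}.

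Suppose that (a) fails, and pass to a subsequence along which $v=\|G\|^{1/2}\to\infty$. (Off the
subsequence we take $f_n=0$.) Let $a$ be a nonnegative unit eigenvector for the top eigenvalue of
$G$, and let $\ell=\sum a_i\sigma_i$. The law of $\ell$ is symmetric, $\E[\ell^2]=v^2$, and
$\E[\ell^4]\le3v^4$ by Theorem~\ref{Thm:Lebowitz}. The Paley--Zygmund inequality gives
$\Pr[\ell\ge v/2]\ge3/32$.

By the Hardy--Littlewood maximal inequality, the set of $x$ for which
$\sup_{r>0}\Pr[|\ell-x|\le r]/(2r)>12/v$ has Lebesgue measure at most $v/4$. So there is
$x\in(0,v/2)$ with
\[
\Pr[|\ell-x|\le r]\le24r/v\qquad\mbox{for all }r\ge0 .
\]
Let $f=\1\{\ell\ge x\}$. Then $\Var(f)\ge3/64$. Also $I_i(f)\le\Pr[|\ell-x|\le2a_i]\le48a_i/v$, so
$\cH(f)\le48^2/v^2\to0$.

Let $\sigma(s)$ be the stationary Glauber dynamics. Since $\cE(\ell)\le1$, we have
$\E(\ell(\sigma(s))-\ell(\sigma(0)))^2\le2s$. Taking $r=\sqrt v$,
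\[
\Pr[f(\sigma(s))\ne f(\sigma(0))]\le24/\sqrt v+2s/v\to0 .
\]
Thus $\Cov(P_sf,f)=\Var(f)-o(1)$, and (c) fails.

Finally, consider growing boxes in $\Z^d$. The norm $\|G_n\|$ lies between the average and the
maximal row sum of $G_n$. By Griffiths' inequality, both converge to
$\sum_{x\in\Z^d}\E[\sigma_0\sigma_x]$, computed in the free infinite-volume measure. This sum is
finite for $\beta<\beta_c$ \cite{ABF} and infinite for $\beta\ge\beta_c$ \cite{Simon}. \qed

\subsection{Increasing events}

The \emph{revealment} of a randomized algorithm that determines $f$ by querying spins is the
maximum over $j$ of the probability that $j$ is queried. For product measures, it was shown in
\cite{BKS} that exploration algorithms of small revealment make $\cH$ small. This too carries
over.

\begin{corollary}\label{Cor:Increasing}
Consider $L$-bounded ferromagnetic Ising models, possibly with external fields, such that
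$\sup\|G_n\|<\infty$. For increasing Boolean functions $f_n$, the following are equivalent:
$\cH(f_n)\to0$; noise sensitivity; Glauber sensitivity; $\W(f_n)\to0$. All of them hold if $f_n$
is determined by an algorithm of revealment $\delta_n\to0$.
\end{corollary}

\begin{proof}
The first property implies the second and the second implies the third, by \eqref{Eq:DSS},
Theorem~\ref{Thm:Pair} and Corollary~\ref{Cor:Glauber}. The fourth implies the first, since by
Lemma~\ref{Lemma:Main},
$\Cov(f,\sigma_i)\ge\E\Cov(f,\sigma_i\mid\sigma_{[n]\setminus\{i\}})\ge bI_i(f)$.

For the rest we may assume $\W(f)>0$. Let $a_i=\Cov(f,\sigma_i)/\sqrt{\W(f)}\ge0$ and
$\ell=\sum a_i\sigma_i$. Then $\Var(\ell)\le\|G\|$ and $\|\ell-P_s\ell\|_2^2\le s\cE(\ell)\le s$. So
\[
\sqrt{\W(f)}=\Cov(P_sf,\ell)+\Cov(f,\ell-P_s\ell)\le\sqrt{\|G\|\Cov(P_{2s}f,f)}+\sqrt s .
\]
As $s>0$ is arbitrary, the third property implies the fourth.

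Finally, follow the conditional expectation of $\ell$ along the algorithm. If $j$ is queried when
the current pinning is $\tau$, the increment of this martingale has conditional variance
$\Cov^\tau(\ell,\sigma_j)^2/\Var^\tau(\sigma_j)\le(Ga)_j^2/b$, by \eqref{Eq:DSS}. So its final value
$\hat\ell$ has variance at most $\delta\|G\|^2/b$. Since the algorithm determines $f$, we get
$\W(f)=\Cov(f,\hat\ell)^2\le\delta\|G\|^2/b$.
\end{proof}

For instance, consider the event that a box is crossed by plus spins. It is determined by
exploring the plus clusters that meet a random cross-section. The revealment tends to zero
provided that the probability of a plus path from a site to distance $r$ tends to zero uniformly
as $r\to\infty$. In this situation Corollary~\ref{Cor:Increasing} gives a qualitative result of
the type proved in \cite{TV}, with no use of planarity or spin-flip symmetry.

\subsection{Two counterexamples}

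Let $\mathrm{Tr}_N$ be the Boolean tribes function on $\{-1,1\}^N$. It is increasing, and under the
uniform measure it has mean $1/2+o(1)$ and $\cH(\mathrm{Tr}_N)=O(\log^2N/N)$ (see \cite{BKS}).

\mn\textbf{Example 5.1.} In Theorem~\ref{Thm:FKG}, condition (b) of Definition~\ref{Def:Tame}
cannot be dropped. Take $N$ blocks of odd size $m\sim\log^2N$ and independent uniform signs
$z_1,\ldots,z_N$. Let each spin of block $k$ equal $z_k$ with probability $3/4$, independently. The
law of the spins is FKG, because the logarithm of the weight of a block is a convex function of
its spin sum. It has finite energy with $b=1/4$.

The block majorities $y_k$ are independent uniform signs. Let $f=\mathrm{Tr}_N(y_1,\ldots,y_N)$. For
$i$ in block $k$ we have $0\le\Cov(f,\sigma_i)\le\Cov(f,y_k)$, so $\W(f)=O(m\log^2N/N)\to0$. But for
fixed $\rho>0$, with probability $1-Ne^{-\Omega(m)}$, every $y_k$ equals the majority of the revealed
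spins in its block. Hence $\Stab_\rho(f)\to1/4$.

\mn\textbf{Example 5.2.} Theorem~\ref{Thm:Pair} does not extend to all tame measures. Let
$f=\mathrm{Tr}_N(\sigma_1,\ldots,\sigma_N)$, and let $\mu$ have density $1+\sigma_0(f-\frac12)$ with
respect to the uniform measure on $\{-1,1\}^{N+1}$. Under every pinning the values of the density
differ by a factor of at most $3$, so $\mu$ is $(\frac14,3)$-tame. Also $\cH(f)\to0$. However,
$\Cov(f,\sigma_0)\to1/4$, so by \eqref{Eq:Lower} $f$ is not noise sensitive.

\section{Open Problems}\label{sec:open}

\textbf{Problem 6.1.} Does Talagrand's correlation inequality \cite{Talagrand} hold for tame FKG
measures, with covariances in place of influences? That is, do increasing Boolean $f,g$ satisfy
$\Cov(f,g)\ge c\,w/\log(2+1/w)$, where $w=\sum_i\Cov(f,\sigma_i)\Cov(g,\sigma_i)$? The logarithm is
needed already for two distant spins of the one-dimensional Ising model.

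\mn\textbf{Problem 6.2.} Definition~\ref{Def:Tame} concerns all pinnings, although the revealing
process meets only typical ones. Can the assumption be weakened enough to cover the
random-cluster model with $q\ge1$ throughout its subcritical phase?

\mn\textbf{Problem 6.3.} Does Theorem~\ref{Thm:Pair} hold for the Sherrington--Kirkpatrick model at
high temperature? Its couplings are only square-summable, so Lemma~\ref{Lemma:Cluster} does not
apply.

\end{document}
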